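\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\one}{\mathbf 1}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Aging at the critical point]{Aging, Response and Effective Temperature
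at the Critical Point above Four Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
After a ferromagnet is quenched to its critical point, response and dissipation
are predicted to stay proportional, with a universal ratio replacing the ratio
one of the Fluctuation Dissipation Theorem (FDT). We prove this for the Langevin
dynamics of the nearest neighbor $\phi^4$ model on $\Z^d$, at a small fixed
coupling, in every dimension $d\ge5$. Each i.i.d.\ initial law with finite
moments falls in one of two classes. Either the magnetization is $o(t^{-1/2})$
and the integrated response in the aging regime is $1/2$ of the integrated
dissipation, or the magnetization is asymptotic to a nonzero multiple of
$t^{-1/2}$ and this ratio is $4/5$. Symmetric laws are in the first class, and
any nonzero shift of the spins moves a law from the first class to the second.
The ratio is the same for all extensive observables that couple to the order
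parameter, and for all local Markovian perturbations.
\end{abstract}

\maketitle

\section{Introduction and outline}

For a system in equilibrium, the Fluctuation Dissipation Theorem (FDT) equates
the response $R(s,t)$ at time $t$ to an impulse at time $s$ with the dissipation
$\partial_s\KK(s,t)$, where $\KK$ is the corresponding covariance and the
temperature $T$ has been absorbed in $R$. Dembo and Deuschel \cite{DD2} proved
it for general Markov processes, and extended it to the limit $s\to\infty$ with
$t-s$ fixed. They also showed that away from equilibrium $R$ depends on which
Markovian perturbation delivers the impulse. Much of the physical interest lies
in the complementary \emph{aging regime}, where $t-s$ is of the order of $s$.
Following Cugliandolo and Kurchan \cite{CK} one writes there
$R=X\partial_s\KK$, and reads $T/X$ as an \emph{effective temperature}
\cite{CKPe}. For this to make sense $X$ should converge, and its limit should
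depend neither on the observables nor on the perturbation.

The basic finite dimensional example is a ferromagnet quenched to its critical
point, whose field theory goes back to \cite{JSS} (see the survey \cite{CG}).
The value $X=1/2$ was computed for the free field in \cite{CKPa}. Godr\`eche and
Luck \cite{GL} proposed that the limiting ratio is universal, so that it equals
$1/2$ above four dimensions. Garriga, Sollich, Pagonabarraga and Ritort
\cite{GSPR} then found, in mean field models, that an initial magnetization
changes it to $4/5$, even though the magnetization tends to zero. Calabrese,
Gambassi and Krzakala \cite{CGK} obtained the same two classes for the $\phi^4$
Langevin dynamics (Model A) by formal perturbation theory.

These predictions have been verified in solvable cases, such as Gaussian,
spherical and mean field models. Rigorous work on aging for diffusions includes
spherical spin glasses \cite{BDG} and the interacting diffusions of \cite{DD1}.
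For non-Gaussian lattice ferromagnets near criticality in high dimension, the
known dynamical results concern relaxation rates: polynomial bounds on
log-Sobolev constants \cite{BD} and on the equilibrium autocorrelation \cite{Hu},
and the order of the spectral gap in hierarchical models \cite{BB}. Closest in
method are \cite{CD,PY}, where comparison principles and Malliavin calculus are
applied to the Allen--Cahn equation with random initial data and no noise. As
noted in \cite{PY}, noise makes the problem much harder, because the mass has to
be renormalized. The maximum principle then bounds the response only by a
growing exponential.

We prove both predictions for the $\phi^4$ model on $\Z^d$, for every $d\ge5$
and every small enough coupling. To our knowledge this is the first rigorous
determination of the ratio $X$ for a critical model that is not exactly
solvable. Theorem \ref{thm:class} sorts the i.i.d.\ initial laws into two classes
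according to the decay of the magnetization. Theorem \ref{thm:fdt} gives the
asymptotics of response and covariance in each class, and deduces a modified FDT
with $X=1/2$ or $X=4/5$. It also shows that the dependence on the perturbation
found in \cite{DD2} disappears in the aging regime, provided the perturbation is
local. Theorem \ref{thm:spin} treats a single spin, as in \cite{GL}.

Most of the work goes into Theorem \ref{thm:crit}, which bounds the derivatives
of the stochastic flow at the critical point, uniformly in the initial
condition. We prove it by a continuity argument in the mass, of the kind used
with the lace expansion \cite{Sl}, though we use no expansion to all orders.
Section \ref{sec:flow} assumes the bounds and draws their first consequences.
Here the Jacobian of the flow is the partition function of a directed polymer in
the potential $3\phi^2$, and we treat it with martingales, as one does in weak
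disorder \cite{Bo}. Section \ref{sec:parity} contains the key estimate,
Proposition \ref{prop:parity}: in equilibrium the second derivative of the flow
is small, because it is odd. The leading effect of being out of equilibrium is
then a third derivative, whose main part has a sign. This closes the argument in
Section \ref{sec:boot}. In Sections \ref{sec:magn} and \ref{sec:resp} we show
that solutions of the linearized equation factor into a slow amplitude and a
stationary field, in the spirit of \cite{Si}, and find the equations for the
amplitudes.

We identify $X$ after integration in $s$, that is, as the slope of the limiting
plot of integrated response against covariance. We do not differentiate the
error terms. Large couplings, Ising spins and dimensions $d\le4$ are not covered.

\section{Setting and results: a modified FDT at the critical point}

Fix $d\ge5$, $\eps>0$ and $\lambda\in\R$. Let $\Delta$ be the lattice Laplacian
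and $W(x)$ independent Brownian motions, and consider
\begin{equation}\label{eq:sde}
d\phi_t(x)=\big[\Delta\phi_t(x)+\lambda\phi_t(x)-\phi_t(x)^3\big]dt
+\sqrt2\,\eps\,dW_t(x),\qquad x\in\Z^d .
\end{equation}
This system has a unique strong solution among configurations of polynomial
growth \cite{SS}. We denote its semi-group by $\bP_t$ and its generator by
$\LL=\sum_y\LL_y$, where $\LL_y$ acts on the spin at $y$, and we write
$\partial_y=\partial/\partial\phi(y)$. On the torus of even side $L$ the dynamics
is reversible for $\mu_L\propto e^{-H/\eps^2}d\phi$, where
$$
H(\phi)=\frac12\sum_{\{x,y\}:\,x\sim y}(\phi(x)-\phi(y))^2
+\sum_x\Big(\frac14\phi(x)^4-\frac\lambda2\phi(x)^2\Big).
$$
For the field $\phi/\eps$ this is the usual $\phi^4$ model with coupling
$\eps^2$. Its critical point is
$$
\lambda_c=\inf\{\lambda:\chi(\lambda)=\infty\},\qquad
\chi(\lambda)=\sum_x\liminf_{L\to\infty}\mu_L(\phi(0)\phi(x)).
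$$
\emph{In the three theorems below, $0<\eps\le\eps_0(d)$ and
$\lambda=\lambda_c$.} We shall see that there is then a unique invariant measure
$\mu$. The initial spins $\phi_0(x)$ are i.i.d.\ and independent of $W$, with a
law $\nu$ that has all moments finite (point masses are allowed). The threshold
$\eps_0(d)>0$ does not depend on $\nu$. Let $m_t=\E\phi_t(0)$.

\begin{theorem}\label{thm:class}
There is $\gamma\in(0,\infty)$, not depending on $\nu$, such that $\sqrt t\,m_t$
converges either to $0$ or to $\pm(2\gamma)^{-1/2}$. Call $\nu$
\emph{unmagnetized} in the first case and \emph{magnetized} in the second. Every
symmetric law is unmagnetized. If $\nu$ is unmagnetized, then its translate by
any $c\ne0$ is magnetized.
\end{theorem}

Let $\GG$ be the space of smooth functions of finitely many spins whose
derivatives of all positive orders are bounded, and let $g_x$ denote the
translate of $g\in\GG$ by $x$. In the framework of \cite{DD2}, a Markovian
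perturbation in the direction $f$ has invariant measure $e^{\de f}\mu$ and, to
first order, generator $\LL+\de\bA_f$. Its response function is
$\bP_s\bA_f\bP_{t-s}g$, and necessarily $\mu((\bA_f+f\LL)\bP_tg)=0$. We use only
this last property, in the following form.

\begin{definition}\label{def:pert}
A \emph{local perturbation} in the direction $f\in\GG$ is a finite sum
$\bA_f=\sum_y\mathsf b_y\partial_y+\sum_{y,z}\mathsf a_{yz}\partial_y\partial_z$,
whose coefficients are continuous functions of finitely many spins of polynomial
growth, such that for all $g\in\GG$ and $t\ge0$,
\begin{equation}\label{eq:adm}
\mu(\bA_f\bP_tg)=\eps^2\sum_y\mu(\partial_yf\,\partial_y\bP_tg).
\end{equation}
\end{definition}

One example is the Langevin perturbation
$\bA_f=\eps^2\sum_y(\partial_yf)\partial_y$. Another is the time change
$\bA_f=-f\sum_{y\in V}\LL_y$ of the spins in a finite set $V$ that supports $f$.
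For $f,g\in\GG$ and $0\le s\le t$, the covariance and the response of the
extensive observable $\sum_xg_x$ are
$$
\KK_{f,g}(s,t)=\sum_x\Cov\big(f(\phi_s),g_x(\phi_t)\big),\qquad
R_{f,g}(s,t)=\sum_x\E\big[(\bA_f\bP_{t-s}g_x)(\phi_s)\big].
$$

\begin{theorem}[Modified Fluctuation Dissipation Theorem]\label{thm:fdt}
There are $\kappa\in(0,1]$ and a linear functional $\alpha$ on $\GG$ with
$\alpha(\phi(0))=1$, neither depending on $\nu$, with the following property.
Set $\theta=0$ if $\nu$ is unmagnetized and $\theta=3/2$ if it is magnetized.
For all $f,g\in\GG$ and every local perturbation, as $t\to\infty$,
\begin{align}
R_{f,g}(s,t)&=\eps^2\kappa\,\alpha(f)\alpha(g)\,(s/t)^\theta+o(1),\label{eq:R}\\
\KK_{f,g}(s,t)&=\eps^2\kappa\,\alpha(f)\alpha(g)\,\frac{2s}{2\theta+1}\,(s/t)^\theta+o(t),
\label{eq:K}
\end{align}
uniformly in $\sqrt t\le s\le t-\sqrt t$ and in $0\le s\le t$, respectively.
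Moreover, uniformly in $0\le s_1\le s_2\le t$,
\begin{equation}\label{eq:fdt}
\int_{s_1}^{s_2}R_{f,g}(s,t)\,ds=X\big[\KK_{f,g}(s_2,t)-\KK_{f,g}(s_1,t)\big]+o(t),
\end{equation}
where $X=(2\theta+1)/(2\theta+2)$. Thus $X=1/2$ for unmagnetized $\nu$, and
$X=4/5$ for magnetized $\nu$.
\end{theorem}

\begin{remark}
When $\alpha(f)\alpha(g)\neq0$ and $s_2-s_1$ is of order $t$, both sides of
\eqref{eq:fdt} are of order $t$. The effective temperature is therefore $2$ or
$5/4$ times that of the bath. Locality cannot be dropped. For symmetric $\nu$ and
odd $f$, the global time change $\bA_f=-f\LL$ of \cite{DD2} has response
$-\partial_t\KK_{f,g}(s,t)$. By \eqref{eq:K}, its average over $t\in[2s,3s]$
tends to zero.
\end{remark}

For a single spin let $\KK(s,t)=\Cov(\phi_s(0),\phi_t(0))$, and let $R(s,t)$ be
the response of $\phi_t(0)$ to the Langevin perturbation in the direction
$\phi(0)$. Let $K(t)$ be the autocovariance of $\phi(0)$ in the stationary process.

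\begin{theorem}\label{thm:spin}
We have $-K'(t)\asymp t^{-d/2}$ for $t\ge1$. If $\nu$ is unmagnetized, then as
$t\to\infty$ with $s/t$ in a compact subset of $(0,1)$,
$$
\KK(s,t)\sim K(t-s)-K(t+s),\qquad R(s,t)\sim-K'(t-s).
$$
Further,
$$
\lim_{\tau\to\infty}\limsup_{s\to\infty}
\Big|\frac{1}{\KK(s,\tau s)}\int_0^sR(v,\tau s)\,dv-\frac12\Big|=0 .
$$
\end{theorem}

\section{Derivatives of the stochastic flow}\label{sec:flow}

Until the end of Section \ref{sec:boot} we let $-1\le\lambda\le\eps\le1$ be
arbitrary. All solutions are driven by the same two-sided Brownian motions. The
$\sigma$-field $\FF_{-\infty}$ is generated by the initial data $\phi_0$, and
$\FF_t$ also by the increments of $W$ up to time $t$. We write $\|\cdot\|_p$ for
the $L^p$ norm of a random variable.

The flow $\Phi_{t,s}:\phi_s\mapsto\phi_t$ is increasing, and changes sign with
$(\phi_s,W)$. We view its derivatives $D^k\Phi_{t,s}$ at $\phi_s$ either as kernels
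in $(x;y_1,\dots,y_k)$ or as multilinear maps. The first three are denoted by
$J_{t,s}$, $Q_{t,s}$ and $S_{t,s}$. Since $J$ is the fundamental solution of
$\partial_t=\Delta+\lambda-3\phi_t^2$, the Feynman--Kac formula gives
\begin{equation}\label{eq:J}
0<J_{t,s}(x,y)\le e^{\lambda(t-s)}p_{t-s}(x-y),\qquad t>s,
\end{equation}
where $p_t$ is the kernel of $e^{t\Delta}$. By Duhamel's formula,
\begin{equation}\label{eq:Q}
Q_{t,s}(\xi_1,\xi_2)=-6\int_s^tJ_{t,v}\big[\phi_v\,(J_{v,s}\xi_1)(J_{v,s}\xi_2)\big]dv .
\end{equation}
Likewise $S=S^0+S^1$, where
$$
S^0_{t,s}(\xi_1,\xi_2,\xi_3)=-6\int_s^tJ_{t,v}\Big[\prod_{i=1}^3J_{v,s}\xi_i\Big]dv,
$$
and $S^1$ is the sum of the three terms
$-6\int_s^tJ_{t,v}[\phi_v\,Q_{v,s}(\xi_i,\xi_j)\,J_{v,s}\xi_k]dv$.

For translation invariant initial data and even $p$, It\^o's formula and
H\"older's inequality show that $z=\|\phi_t(0)\|_p^2$ satisfies
$z'\le2\lambda z-2z^2+2(p-1)\eps^2$. So the solutions started from the constants
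$\pm n$ converge monotonically to solutions $\phi^\pm$ on $t>0$. Every solution
started at or before time $0$ lies between $\phi^-$ and $\phi^+$, and hence
\begin{equation}\label{eq:mom}
\|\phi_t(x)\|_p\le C_p\,(t^{-1/2}+\eps^{1/2}).
\end{equation}
The same differential inequality shows that $\sup_{t\ge0}\|\phi_t(0)\|_p<\infty$
for our i.i.d.\ data. We shall use the Clark--Ocone formula, in which the
Malliavin derivative at time $v$ and site $c$ acts as
$\sqrt2\,\eps\,\partial/\partial\phi_v(c)$. On a torus this calculus is classical.
Since \eqref{eq:J}--\eqref{eq:mom} are uniform in the size of the torus, it
extends to $\Z^d$ by dominated convergence.

\medskip\noindent{\bf Norms}. Let $\jb t=1+t$ and
$$
h^{(m)}_t(x)=\jb t^{-d/2}\exp\big(-m(|x|^2/\jb t)^{1/4}\big),\qquad h_t=h_t^{(1)}.
$$
With constants depending only on $d$ and $m$,
\begin{equation}\label{eq:h}
\sum_xh^{(m)}_t(x)\le C,\qquad p_t\le Ch_t^{(m)},\qquad
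h^{(m)}_s*h^{(m)}_t\le Ch^{(m)}_{s\vee t}\le C'h^{(m)}_{s+t}.
\end{equation}
For the convolution bound use
$\sqrt a+\sqrt b\ge\sqrt{a+b}+\frac12\sqrt{a\wedge b}$ when $\jb s$ and $\jb t$ are
within a factor $16$, and subadditivity of the square root otherwise.

For a non-negative kernel $a$, symmetric in $y_1,\dots,y_k$, let
$$
|a|_t=\sup_{x,y_1}\frac1{h_t(x-y_1)}\sum_{y_2,\dots,y_k}a(x;y_1,\dots,y_k).
$$
We denote by $N_{k,p}(t)$ the value of $|a|_t$ for
$a=\sup_{\phi_0}\|D^k\Phi_{t,0}\|_p$, the supremum being taken entry by entry
over all deterministic initial conditions. If $\xi$ is $\FF_s$-measurable, then
conditioning on $\FF_s$ gives
$$
\|D^k\Phi_{t,s}(x;y_1,\dots,y_k)\,\xi\|_p\le
\sup_{\phi_0}\|D^k\Phi_{t-s,0}(x;y_1,\dots,y_k)\|_p\,\|\xi\|_p .
$$
So composing derivatives over consecutive time intervals costs no integrability,
and only products over the same interval need H\"older's inequality. By
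\eqref{eq:h}, the norm $|\cdot|_t$ of such a composition is at most a constant
times the product of the norms of its factors. We refer to this as the
\emph{composition rule}.

Let $F^x_t(\phi)=\E[\phi_t(x)\,|\,\phi_0=\phi]$. We fix $P=512$, which is large
enough for all our uses of H\"older's inequality, and a small $\eta>0$ specified
below. The following hypothesis is in force in Sections \ref{sec:flow} and
\ref{sec:parity}.

\begin{assumption}[$\mathrm H(B)$]\label{ass}
For all $t>0$ and $x,y\in\Z^d$,
\begin{gather}
N_{1,P}(t)\le B\jb t^{\eta},\tag{H1}\\
N_{2,P/4}(t)\le B\jb t^{0.52},\tag{H2}\\
\|\phi^+_t(0)-\phi^-_t(0)\|_P\le Bt^{-1/2},\tag{H3}\\
\|\partial_yF^x_t(\psi_0)\|_P\le Bh_t(x-y).\tag{H4}
\end{gather}
\end{assumption}

Here $\psi_t=\lim_n\Phi_{t,-n}(0)$ is the stationary solution, which exists by
(H3). By (H3) its law $\mu$ is also the only invariant measure. Hence $\mu$ is even
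and is the limit of $\mu_L$, and $\psi$ is reversible. A bar, as in $\bar J$,
$\bar Q$, $\bar S$, marks a derivative taken along $\psi$, and $\bar N_{k,p}(t)$
is the norm $|\cdot|_t$ of its entrywise $L^p$ norms. The composition rule holds
for these norms too, if H\"older's inequality is used for all factors.

Constants $C_0$ depend only on $d$, and constants $C$ only on $d$ and $B$. We
always assume that $\eps$ is small in terms of $d$ and $B$. An exponent written
$a+$ stands for $a+c\eta$, where $c\ge1$ is a numerical constant that may change
from line to line. Finitely many such $c$ occur, and we fix $\eta$ so that
$c\eta<10^{-5}$ for all of them.

\begin{lemma}\label{lem:higher}
We have $N_{3,P/8}(t)\le C\jb t^{1.04+}$, $N_{4,P/16}(t)\le C\jb t^{1.56+}$ and
\begin{equation}\label{eq:tail}
\sup_{\phi_0}\|J_{t,0}(x,y)\|_P\le C\jb t^{0+}h^{(201)}_t(x-y).
\end{equation}
\end{lemma}

\begin{proof}
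Split a time interval $I$ into an earlier half $I'$ and a later half $I''$. By
the chain rule,
\begin{equation}\label{eq:chain}
D^k\Phi_I=J_{I''}D^k\Phi_{I'}+D^k\Phi_{I''}(J_{I'}\cdot,\dots,J_{I'}\cdot)+E^k_I .
\end{equation}
Here $E^2_I=0$, and $E^3_I$ consists of three terms $Q_{I''}(Q_{I'},J_{I'})$, while
$E^4_I$ consists of terms of the types $Q(Q,Q)$, $Q(S,J)$ and $S(Q,J,J)$. Iterate
\eqref{eq:chain} until the intervals have length at most $1$. Then
$D^k\Phi_{t,0}$ becomes a sum over dyadic subintervals $I=[s,s']$ of terms
\begin{equation}\label{eq:dyadic}
J_{t,s'}\,E^k_I(J_{s,0}\cdot,\dots,J_{s,0}\cdot),
\end{equation}
except that for the shortest intervals $E^k_I$ is replaced by $D^k\Phi_I$. On
those intervals all norms are bounded, by Duhamel's formula, \eqref{eq:J} and
\eqref{eq:mom}. There are $t/\sigma$ intervals of length $\sigma$. By the
composition rule, applied first for $k=3$ and then for $k=4$, each contributes at
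most $C\jb t^{0+}\jb\sigma^{0.52(k-1)}$. Summing over $\sigma$ gives the first two claims.

For \eqref{eq:tail}, cut $[0,t]$ into $n=2\cdot201^4$ equal parts. By (H1) and
\eqref{eq:h} the left side is at most $C\jb t^{n\eta}h_{t/n}(x-y)$, and
$h_{t/n}\le Ch_t^{(201)}$ if $t\ge n$. For $t\le n$ use \eqref{eq:J}.
\end{proof}

\medskip\noindent{\bf Windows}. Let $\DD(\tau)$ be the list
$\tau,\tau/2,\tau/4,\dots$, stopped at its first element below $4$. Put
$Y^\rho=Q_{\rho,\rho/2}(J_{\rho/2,0}\cdot,J_{\rho/2,0}\cdot)$ for $\rho\ge4$, and
$Y^\rho=Q_{\rho,0}$ for $\rho<4$. By \eqref{eq:Q},
\begin{equation}\label{eq:window}
Q_{\tau,0}=\sum_{\rho\in\DD(\tau)}J_{\tau,\rho}Y^\rho .
\end{equation}
The kernel $q_\rho(b;z,c)=\sup_{\phi_0}\|Y^\rho(b;z,c)\|_4$ is symmetric in
$(z,c)$. By (H1) and (H2),
\begin{equation}\label{eq:q}
\sum_cq_\rho(b;z,c)+\jb\rho^{d/2}\sup_cq_\rho(b;z,c)\le C\jb\rho^{0.52+}h_\rho(b-z).
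\end{equation}
Conditioning the terms of \eqref{eq:window} on $\FF_\rho$ and using
Cauchy--Schwarz, we get
\begin{equation}\label{eq:D2F}
|\partial_z\partial_cF^x_\tau|\le\sum_{\rho\in\DD(\tau)}\sum_b
\big(\bP_\rho[(\partial_bF^x_{\tau-\rho})^2]\big)^{1/2}q_\rho(b;z,c).
\end{equation}
The same holds with $\sum_xF^x$ in place of $F^x$.

We say that $\ell:\Z^d\to\R_+$ has \emph{mass $a$ and scale $\rho$} if
$\sum\ell\le a$ and $\sup\ell\le a\jb\rho^{-d/2}$. In that case $h_v*\ell$ has mass
$Ca$ and scale $v\vee\rho$. For instance $\ell_\rho(z-c):=\sum_bq_\rho(b;z,c)$ has
mass $C\jb\rho^{0.52+}$ and scale $\rho$.

\begin{lemma}\label{lem:conc}
Let $2\le p\le2P$.

{\rm(a)} Let $Z$ be a function of $(\phi_s,\psi_s)$ whose derivatives in
$\phi_s(c)$ and $\psi_s(c)$ are bounded in $L^p$ by $\sum_i\ell^i(c)$, where
$\ell^i$ has mass $a_i$ and scale $\rho_i$. Then
$$
\|Z-\E[Z|\FF_{-\infty}]\|_p\le C\eps\sum_ia_i\jb{\rho_i}^{-0.75+}.
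$$

{\rm(b)} Let $\xi_t$ be either $J_{t,s}\xi_s$ with $\xi_s$ being
$\FF_s$-measurable, or the difference of two solutions. For $s\le s'\le t$,
$$
\big\|\E[\xi_t(x)|\FF_{s'}]-\E[\xi_t(x)|\FF_s]\big\|_p^2\le
C\eps^2\int_s^{s'}\jb{t-v}^{-1.46}\sup_z\|\xi_v(z)\|_p^2\,dv .
$$

{\rm(c)} For any solution $\phi$, including $\phi^\pm$ and $\psi$,
$$
\big\|\E[\phi_t(x)|\FF_{t/2}]-\E[\phi_t(x)|\FF_{-\infty}]\big\|_p\le C\eps\jb t^{-0.7}.
$$

{\rm(d)} For functions $Z,Z'$ of i.i.d.\ initial data with law $\nu$,
$$
\|Z-\E Z\|_p^2\le C_\nu\sum_c\sup|\partial_cZ|^2,\qquad
|\Cov(Z,Z')|\le C_\nu\sum_c\sup|\partial_cZ|\,\sup|\partial_cZ'| .
$$
\end{lemma}

\begin{proof}
By the Burkholder--Davis--Gundy and Minkowski inequalities, for adapted $G$,
\begin{equation}\label{eq:bdg}
\Big\|\sum_c\int G_v(c)\,dW_v(c)\Big\|_p^2\le C_0\sum_c\int\|G_v(c)\|_p^2\,dv .
\end{equation}
We apply this to the Clark--Ocone integrand, omitting here and later its factor
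$\sqrt2\,\eps$. In (a), conditional Cauchy--Schwarz and (H1) bound the $L^p$ norm
of the integrand at time $s-v$ by $C\jb v^\eta\sum_ih_v*\ell^i$. Since
$\|h_v*\ell^i\|_{\ell^2}^2\le Ca_i^2\jb{v\vee\rho_i}^{-5/2}$, the claim follows.
In (b) the integrand is $\sum_z\partial_z\partial_cF^x_{t-v}\,\xi_v(z)$. For a
difference of solutions the second derivative is averaged over the segment
joining them. By (H2) the $L^p$ norm is at most
$B\jb{t-v}^{0.52}h_{t-v}(x-c)\sup_z\|\xi_v(z)\|_p$. In (c) the integrand is
$\partial_cF^x_{t-v}(\phi_v)$, and we use (H1). For (d), reveal the initial spins
one at a time. The martingale difference of $Z$ at $c$ has $L^p$ norm at most
$2\|\phi_0(0)\|_p\sup|\partial_cZ|$.
\end{proof}

Let $r_t(x-y)=\E\bar J_{t,0}(x,y)=\mu(\partial_yF_t^x)$ be the equilibrium response
kernel, and let $\hat r_t=\sum_xr_t(x)$.

\begin{lemma}\label{lem:weak}
For every deterministic initial condition,
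\begin{equation}\label{eq:weak}
\|J_{t,0}(x,y)-\E J_{t,0}(x,y)\|_{2P}\le C\eps\jb t^\eta h_t(x-y).
\end{equation}
In equilibrium there is no factor $\jb t^\eta$:
\begin{equation}\label{eq:weakeq}
\bar N_{1,P/2}(t)\le C,\qquad
\|\partial_yF^x_t(\psi_0)-r_t(x-y)\|_P\le C\eps h_t(x-y).
\end{equation}
\end{lemma}

\begin{proof}
Let $v\in[0,t]$, $\tau=t-v$, $m=v\wedge\tau$ and $\rho\in\DD(\tau)$. We claim that
$$
T_{v,\rho}(c):=\sum_{b,z}h_{\tau-\rho}(x-b)\,q_\rho(b;z,c)\,h_v(z-y)
$$
satisfies
\begin{equation}\label{eq:T}
\|T_{v,\rho}\|_{\ell^2}\le C\jb\rho^{0.52+}\jb{\rho\vee m}^{-d/4}h_t(x-y).
\end{equation}
By \eqref{eq:q}, $\|q_\rho(b;z,\cdot)\|_{\ell^2}\le C\jb\rho^{0.52-d/4+}h_\rho(b-z)$.
With Minkowski's inequality this proves \eqref{eq:T} when $\jb m\le16\jb\rho$.
Otherwise $h_{\tau-\rho}\le Ch_\tau$, and $h_\rho\le Ch^{(2)}_{\rho'}$ for some
$\rho'\le m$. By Cauchy--Schwarz and \eqref{eq:q},
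$$
\|T_{v,\rho}\|^2_{\ell^2}\le C\jb\rho^{1.04+}(h_\tau^2*h_\rho*h_v^2)(x-y).
$$
Since $h_v^2=\jb v^{-d/2}h^{(2)}_v$, this convolution is at most
$C\jb m^{-d/2}h_t(x-y)^2$, which proves \eqref{eq:T}. Consequently,
\begin{equation}\label{eq:Tsum}
\int_0^t\jb m^{2\eta}\Big\|\sum_{\rho\in\DD(\tau)}T_{v,\rho}\Big\|_{\ell^2}^2dv
\le Ch_t(x-y)^2\int_0^t\jb m^{-1.46+}dv\le Ch_t(x-y)^2 .
\end{equation}

The Clark--Ocone integrand of $J_{t,0}(x,y)$ is
$\sum_z\partial_z\partial_cF^x_\tau(\phi_v)J_{v,0}(z,y)$. Let
$A=\sup_{v\le t}\jb v^{-\eta}N_{1,2P}(v)$, which is finite by \eqref{eq:J}. By
\eqref{eq:D2F} and (H1), the $L^{2P}$ norm of the integrand is at most
$AB\jb t^\eta\jb m^\eta\sum_\rho T_{v,\rho}(c)$. So by \eqref{eq:bdg} and
\eqref{eq:Tsum} the left side of \eqref{eq:weak} is at most
$C\eps A\jb t^\eta h_t(x-y)$. This gives $A\le B+C\eps A$, hence $A\le2B$ and
\eqref{eq:weak}.

In equilibrium let $\bar A=\sup_{v\le t}\bar N_{1,P/2}(v)$. For $v\le t/2$ use (H4)
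in \eqref{eq:D2F} and (H1) for $\bar J_{v,0}$. For $v>t/2$ use (H1) in
\eqref{eq:D2F} and $\bar A$ for $\bar J_{v,0}$. In both cases the $L^{P/2}$ norm of
the integrand is at most $C(1+\bar A)\jb m^\eta\sum_\rho T_{v,\rho}(c)$. As
$\E[\bar J_{t,0}(x,y)|\FF_0]=\partial_yF^x_t(\psi_0)$, we get
$\bar A\le B+C\eps(1+\bar A)$. Finally, by \eqref{eq:q}, \eqref{eq:D2F} and (H4),
$c\mapsto\|\partial_c\partial_yF^x_t(\psi_0)\|_P$ is bounded by a sum over
$\rho\in\DD(t)$ of functions of mass $C\jb\rho^{0.52+}h_t(x-y)$ and scale $\rho$.
Now apply Lemma \ref{lem:conc}(a).
\end{proof}

Reversibility bounds $r_t$ with a constant that does not depend on $B$. First,
by time reversal of the Feynman--Kac formula,
\begin{equation}\label{eq:rev}
\E[\bar J_{s,0}(z,y)|\psi_s]=\partial_zF^y_s(\psi_s),\qquad
r_{t+s}(x-y)=\sum_z\mu(\partial_zF^x_t\,\partial_zF^y_s).
\end{equation}
Second, integration by parts gives the equilibrium FDT,
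\begin{equation}\label{eq:eqfdt}
\eps^2r_t(x)=-\partial_t\E[\psi_0(0)\psi_t(x)].
\end{equation}

\begin{lemma}\label{lem:eq}
We have $r_t\le C_0h_t$. The functions $\hat r_t$ and $r_t(0)$ are non-increasing
and convex in $t$, and $\hat r_0=1$.
\end{lemma}

\begin{proof}
We start on the torus. By \eqref{eq:eqfdt} and the spectral theorem, the Fourier
transform of $r_t$ is $\tilde r_t(k)=\eps^{-2}\int_0^\infty ae^{-at}\varrho_k(da)$,
where $\varrho_k$ is a positive measure of mass
$\sum_xe^{ik\cdot x}\mu_L(\phi(0)\phi(x))$. This gives monotonicity and convexity.
The infrared bound of \cite{FSS} states that for $k\ne0$ this mass is at most
$\eps^2/\omega(k)$, where $\omega(k)=2\sum_i(1-\cos k_i)$. Hence
\begin{equation}\label{eq:ir}
0\le\tilde r_t(k)\le\min\{1,1/(t\omega(k))\}.
\end{equation}
Next, $r_t(x-y)=(e_y,e^{-t\HH}e_x)$, where $e_x$ is the $x$-th coordinate vector
and $\HH=-\LL+\mathrm{Hess}\,H$ acts on vector fields $G$ in $L^2(\mu_L)$, see
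\cite{HS}. This operator is non-negative, since by integration by parts
$(G,\HH G)\ge\eps^2\mu_L((\mathrm{div}\,G-\eps^{-2}\nabla H\cdot G)^2)$. We now use
the method of Davies \cite{Da}. If $w$ is a $\beta$-Lipschitz function of the site,
the symmetric part of $e^w\HH e^{-w}$ is at least $-2d(\cosh\beta-1)$. So for any
cube $V$,
$$
\sum_{x,y\in V}e^{w(x)-w(y)}r_t(x-y)\le|V|e^{2dt(\cosh\beta-1)}.
$$
Take $w(x)=\pm\beta x_i$ on $V$, let $L\to\infty$ and then $V\uparrow\Z^d$. We obtain
on $\Z^d$ both \eqref{eq:ir} and
$\sum_xe^{\pm\beta x_i}r_t(x)\le e^{2dt(\cosh\beta-1)}$.

Let $a$ be the $d$-fold convolution power of $r_{t/2d}$. Then
$\sup a\le C_0\jb t^{-d/2}$ by \eqref{eq:ir}, and
$\sum_xa(x)e^{|x|_\infty/\sqrt{\jb t}}\le C_0$. Hence $a*a\le C_0h_t$. By
\eqref{eq:rev} and \eqref{eq:weakeq}, $|r_{t+s}-r_t*r_s|\le C\eps^2h_{t+s}$.
Applying this $2d-1$ times gives $r_t\le a*a+C\eps^2h_t$.
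\end{proof}

\section{Parity and the expansion around equilibrium}\label{sec:parity}

We first reduce bounds on $Q$ to bounds on conditional expectations. For
$\sigma\ge2$, $t\in[\sigma,2\sigma]$ and $v\le t$, define a function of $\phi_v$ by
$$
\Lambda_v(x;z,z')=\E\big[Q_{t,\sigma\vee v}
(J_{\sigma\vee v,v}e_z,J_{\sigma\vee v,v}e_{z'})(x)\,\big|\,\FF_v\big].
$$
Its derivative is the expectation of compositions of the types $S(J,J,J)$ and
$Q(Q,J)$. So by Lemma \ref{lem:higher},
\begin{equation}\label{eq:dLam}
\sum_{z,z'}\sup|\partial_c\Lambda_v(x;z,z')|\le C\jb{t-v}^{1.04+}h_{t-v}(x-c).
\end{equation}

\begin{lemma}\label{lem:red}
Let $a\ge\eps$ and $0.29\le\beta\le1$. Suppose that for all $\sigma,t,x,z,z'$,
$$
\|\Lambda_{\sigma/2}(x;z,z')\|_{P/2}\le a\sigma^{\beta-d}.
$$
If this holds for all deterministic initial conditions, then
$N_{2,P/4}(t)\le C(1+a)\jb t^{0.99\beta+0.01+}$. If it holds for $\psi$, then
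$\bar N_{2,P/4}(t)\le C(\sqrt\eps+a^{0.99})\jb t^{0.99\beta+0.01+}$.
\end{lemma}

\begin{proof}
Fix $y,y'$ and let $Y_t=Q_{t,\sigma}(J_{\sigma,0}e_y,J_{\sigma,0}e_{y'})$, with
$Y_v=0$ for $v\le\sigma$. The Clark--Ocone integrand of $Y_t(x)$ is
$$
\sum_z\partial_z\partial_cF^x_{t-v}(\phi_v)Y_v(z)
+\sum_{z,z'}\partial_c\Lambda_v(x;z,z')J_{v,0}(z,y)J_{v,0}(z',y').
$$
Let $A$ be the supremum of $\|Y_t(x)\|_{P/4}$ over $x$ and $t\le2\sigma$. Apply
\eqref{eq:bdg} on $[\sigma/2,t]$. As in Lemma \ref{lem:conc}(b), the first sum
contributes $C\eps A$. By \eqref{eq:dLam} and (H1), the second contributes
$$
C\eps\sigma^{-d+}\Big(\int_0^{2\sigma}\jb\tau^{2.08-2.5+}d\tau\Big)^{1/2}
\le C\eps\sigma^{0.29-d+}.
$$
Also $\E[Y_t(x)|\FF_{\sigma/2}]=\sum_{z,z'}\Lambda_{\sigma/2}(x;z,z')
J_{\sigma/2,0}(z,y)J_{\sigma/2,0}(z',y')$ has $L^{P/4}$ norm at most
$Ca\sigma^{\beta-d+}$. Hence $A\le Ca\sigma^{\beta-d+}$.

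This bound has no spatial decay. On the other hand, \eqref{eq:Q},
\eqref{eq:mom} and \eqref{eq:tail} give
$$
\|Y_{2\sigma}(x)\|_{P/4}\le C\sigma^{1+}h^{(100)}_{2\sigma}(x-y)\,h^{(100)}_{2\sigma}(x-y').
$$
The geometric mean of the two bounds, with weights $0.99$ and $0.01$, is
$$
\|Y^{2\sigma}(x;y,y')\|_{P/4}\le
Ca^{0.99}\sigma^{0.99\beta+0.01+}h_{2\sigma}(x-y)h_{2\sigma}(x-y').
$$
Insert this in \eqref{eq:window}. By \eqref{eq:Q} and \eqref{eq:mom}, the
remaining window $Y^\rho$ with $\rho<4$ has norm at most $C$, and at most
$C\sqrt\eps$ in equilibrium.
\end{proof}

\begin{proposition}\label{prop:parity}
We have $\bar N_{2,P/4}(t)\le C\sqrt\eps\,\jb t^{0.3}$.
\end{proposition}

\begin{proof}
Fix $\sigma,t,x$ and let $A(v)=\sup_{z,z'}\|\Lambda_v(x;z,z')\|_{P/2}$, with
$\Lambda_v$ evaluated at $\psi_v$. Under the change of sign $J$ is even and $Q$ is
odd. So $\Lambda_v$ has mean zero, and Lemma \ref{lem:conc}(a) bounds $A(v)$ in
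terms of its gradient. Let $n=\lceil\log_2\sigma\rceil$ and $L=\sigma/(4n)$. For
$\sigma/2\le v\le3\sigma/4$, viewing $\Lambda$ as a bilinear form,
$$
\Lambda_v(e_z,e_{z'})=\E[\Lambda_{v+L}(J_{v+L,v}e_z,J_{v+L,v}e_{z'})\,|\,\FF_v].
$$
Differentiate in $\psi_v(c)$. When the derivative falls on $\Lambda_{v+L}$, by
\eqref{eq:dLam} and (H1) the result is at most $C\sigma^{1.04-d+}h_{t-v}(x-c)$.
When it falls on $J_{v+L,v}e_z$, by \eqref{eq:window} and the Markov property we get
$$
\sum_{\rho\in\DD(L)}\E\big[\Lambda_{v+\rho}\big(Y^\rho(e_z,e_c),J_{v+\rho,v}e_{z'}\big)
\,\big|\,\FF_v\big],
$$
where $Y^\rho$ is shifted to start at time $v$. By conditional Cauchy--Schwarz,
the $\rho$-th term has $L^{P/2}$ norm at most
$CA(v+\rho)\jb\rho^\eta\ell_\rho(z-c)$. The factor $J_{v+L,v}e_{z'}$ is treated in the
same way. Since $\sum_{\rho\in\DD(L)}\jb\rho^{0.52-0.75+}\le C$, we obtain
$$
A(v)\le C\eps\sigma^{0.29-d+}+C\eps\sup_{v\le v'\le v+L}A(v').
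$$
Iterate this $n$ times, starting from $v=\sigma/2$. The times reached are at most
$3\sigma/4$, and there $A\le C\sigma^{0.52-d+}$ by (H1) and (H2). Since
$(C\eps)^n\le2C\eps/\sigma$, we conclude that
$A(\sigma/2)\le C\eps\sigma^{0.29-d+}$. Now apply Lemma \ref{lem:red}.
\end{proof}

Insert this bound and \eqref{eq:weakeq} in the expansion \eqref{eq:dyadic} of
$\bar S_{t,0}$. The parts $\bar S^0$ of the shortest intervals add up to
$\bar S^0_{t,0}$. Their parts $\bar S^1$ contain two factors $\psi$, so by
\eqref{eq:mom} each contributes at most $C\eps$ times its length. A longer interval, of length
$\sigma$, contributes at most $C\eps\sigma^{0.6}$. Therefore
\begin{equation}\label{eq:S}
\big|\,\|\bar S^0_{t,0}\|_{P/32}\big|_t\le Ct,\qquad
\big|\,\|\bar S^1_{t,0}\|_{P/32}\big|_t\le C\eps t .
\end{equation}

\begin{proposition}\label{prop:taylor}
Let $\phi$ be any solution started at time $0$, or $\phi^+$, and let
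$\de=\phi-\psi$. For $s\ge1$ and $s\le s'\le s+s^{4/5}$,
\begin{align}
&\big\|\big(\de_{s'}-\bar J_{s',s}\de_s
-\tfrac16\bar S_{s',s}(\de_s,\de_s,\de_s)\big)(x)\big\|_8\le Cs^{-3/4},\label{eq:T0}\\
&\big\|\big(J_{s',s}-\bar J_{s',s}
-\tfrac12\bar S_{s',s}(\de_s,\de_s,\cdot)\big)(x,y)\big\|_8
\le Cs^{-1/4}h_{s'-s}(x-y),\label{eq:T1}\\
&\sum_{z,z'}\|Q_{s',s}(x;z,z')\|_8\le Cs^{0.3}.\label{eq:T2}
\end{align}
\end{proposition}

\begin{proof}
By (H3), $\|\de_s(x)\|_P\le Bs^{-1/2}$. Expand $\Phi_{s',s}$ and its first two
derivatives around $\psi_s$, with an integral remainder involving
$D^4\Phi_{s',s}$. We have $\bar N_{2,P/4}(s'-s)\le Cs^{0.24}$ and
$N_{4,P/16}(s'-s)\le Cs^{1.25}$. So the left sides of \eqref{eq:T0} and
\eqref{eq:T1} are at most $C(s^{0.24-1}+s^{1.25-2})$ and
$C(s^{0.24-0.5}+s^{1.25-1.5})h_{s'-s}(x-y)$. By \eqref{eq:S}, the left side of
\eqref{eq:T2} is at most $C(s^{0.24}+s^{0.8-0.5}+s^{1.25-1})$.
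\end{proof}

For $s_0\ge1$, the \emph{blocks} of $[s_0,t]$ are the intervals $[s_i,s_{i+1}]$,
where $s_{i+1}=(s_i+s_i^{4/5})\wedge t$. We write $\rho_i=s_{i+1}-s_i$, and note that
\begin{equation}\label{eq:blocks}
\sum_is_i^{-a}\le C_a\,s_0^{1/5-a},\qquad a>1/5 .
\end{equation}

\section{Bounds up to the critical point}\label{sec:boot}

\begin{proposition}\label{prop:boot}
If $B=B(d)$ is large enough and $\eps\le\eps_0(d)$, then for all
$\lambda\in[-1,\eps]$, $\mathrm H(B)$ implies $\mathrm H(B/2)$.
\end{proposition}

\begin{proof}
We show that (H1)--(H4) hold with a constant $C_0$ in place of $B$. For (H4) this
follows from \eqref{eq:weakeq} and Lemma \ref{lem:eq}. For the other three we first
choose $t_0=t_0(B)$ large, and then $\eps\le1/t_0$ small. For $t\le t_0$ they follow
from \eqref{eq:J}--\eqref{eq:mom}. So let $t>t_0$.

\smallskip\noindent\emph{Proof of {\rm(H2)}.} After a time shift, $\Lambda_{\sigma/2}$
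is the expectation of $Q_{t',\sigma/2}(J_{\sigma/2,0}e_z,J_{\sigma/2,0}e_{z'})$ for
some $t'\le3\sigma/2$. By \eqref{eq:Q} this is a sum, over the $O(\sigma^{1/5})$
blocks of $[\sigma/2,t']$, of
$J_{t',s_{i+1}}Q_{s_{i+1},s_i}(J_{s_i,0}e_z,J_{s_i,0}e_{z'})$. By \eqref{eq:T2} and
(H1) we get $|\Lambda_{\sigma/2}|\le C\sigma^{0.5-d+}$. So Lemma \ref{lem:red} gives
$N_{2,P/4}(t)\le C\jb t^{0.51}\le\jb t^{0.52}$.

\smallskip\noindent\emph{Proof of {\rm(H1)}.} Let
$G(s)=\E(\bar J_{t,s}J_{s,0})(x,y)$. Then $G(t)=\E J_{t,0}(x,y)$, and by
\eqref{eq:J} and Lemma \ref{lem:eq},
$G(t_0)\le e\,(r_{t-t_0}*p_{t_0})(x-y)\le C_0h_t(x-y)$. Over a block of $[t_0,t]$,
$$
G(s_{i+1})-G(s_i)=\E\big(\bar J_{t,s_{i+1}}
(J_{s_{i+1},s_i}-\bar J_{s_{i+1},s_i})J_{s_i,0}\big)(x,y).
$$
Insert \eqref{eq:T1}. The kernel $\bar S^0(\de,\de,\cdot)$ is non-positive, while $J$
and $\bar J$ are non-negative, so this term may be dropped. By \eqref{eq:S},
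\eqref{eq:weakeq} and (H1), the rest is at most
$C(\eps\rho_i/s_i+s_i^{-1/4})s_i^\eta h_t(x-y)$. Summing,
$$
\E J_{t,0}(x,y)\le\big[C_0+C(\eps+t_0^{-1/20})t^\eta\big]h_t(x-y),
$$
and we conclude by \eqref{eq:weak}.

\smallskip\noindent\emph{Proof of {\rm(H3)}.} Take $\de=\phi^+-\psi\ge0$ and the
blocks of $[t/2,t]$. Let $a_i=\E(\bar J_{t,s_i}\de_{s_i})(0)\ge0$. Since
$\hat r\le1$, Jensen's inequality gives
$\E(\bar J_{t,v}[(\bar J_{v,s_i}\de_{s_i})^3])(0)\ge a_i^3$. So by \eqref{eq:T0} and
\eqref{eq:S},
$$
a_{i+1}\le a_i-\rho_ia_i^3+b_i,\qquad b_i=C(\eps\rho_is_i^{-3/2}+s_i^{-3/4}),
$$
and $\sum b_i\le C(\eps+t_0^{-1/20})t^{-1/2}\le t^{-1/2}$. The sequence
$\tilde a_i=a_i-\sum_{j<i}b_j$ is non-increasing. As long as it is positive,
$\tilde a_{i+1}\le\tilde a_i-\rho_i\tilde a_i^3$, which implies
$\tilde a_{i+1}^{-2}\ge\tilde a_i^{-2}+2\rho_i$. Its last term is therefore at most
$t^{-1/2}$, so $\E\phi^+_t(0)=-\E\phi^-_t(0)\le2t^{-1/2}$. By Lemma
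\ref{lem:conc}(b),(c), $\phi^+_t(0)-\phi^-_t(0)$ is within $C\eps t^{-1/2}$ of its
mean in $L^P$.
\end{proof}

From now on $B$ is fixed. Let $\kappa=\lim_{t\to\infty}\hat r_t$.

\begin{theorem}\label{thm:crit}
For $\eps\le\eps_0(d)$ we have $\lambda_c\in(-1,\eps)$. At $\lambda=\lambda_c$,
Assumption \ref{ass} holds and $1-C\eps\le\kappa\le1$.
\end{theorem}

\begin{proof}
Assume $\mathrm H(B)$ at some $\lambda$, and let
$u^{(t)}(y)=\sum_x\partial_yF^x_t$. By \eqref{eq:rev},
\begin{equation}\label{eq:uu}
\mu(u^{(t)}(0))=\hat r_t,\qquad\mu\big(u^{(t)}(0)u^{(s)}(0)\big)=\hat r_{t+s}.
\end{equation}
So the $L^2(\mu)$ norm $n_t$ of $u^{(t)}(0)$ decreases from $1$ to $\sqrt\kappa$. By
\eqref{eq:D2F}, the $L^2(\mu)$ norm of $\partial_cu^{(t)}(0)$ is at most
$\sum_{\rho\in\DD(t)}n_{t-\rho}\ell_\rho(c)$. Hence Lemma \ref{lem:conc}(a) gives
\begin{equation}\label{eq:n}
n_t\le n_{t/2}^2+C\eps\big(n_{t/2}+\jb t^{-1/5}\big).
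\end{equation}
It follows that either $\kappa\ge1-C\eps$, or $\kappa=0$ and $n_t=O(t^{-1/5})$.

Call $\lambda\in[-1,\eps]$ \emph{good} if $\mathrm H(B/2)$ holds and $\kappa=0$. By
\eqref{eq:J}--\eqref{eq:mom}, $\lambda=-1$ is good. We claim that at a good $\lambda$,
\begin{equation}\label{eq:contr}
\lim_{t\to\infty}\sum_y\sup_{\phi_0}\|J_{t,0}(0,y)\|_P=0 .
\end{equation}
Let $t=s+\rho$ with $\rho=s^{4/5}$. Interpolating between $L^1$ and $L^4$ we have
$\sum_z\|\bar J_{t,s}(0,z)\|_2\le C\hat r_\rho^{1/3}=O(s^{-8/75})$. By
\eqref{eq:T1} and \eqref{eq:S},
$\|(J_{t,s}-\bar J_{t,s})(0,z)\|_2\le Cs^{-1/5}h_\rho(z)$. Using (H1) for $J_{s,0}$, we
get $\sum_y\sup_{\phi_0}\|J_{t,0}(0,y)\|_1=O(t^{-1/10})$. Interpolation with the
$L^{2P}$ bound \eqref{eq:weak} now shows that the sum in \eqref{eq:contr} is
$O(t^{\eta-1/(20P)})$, which proves the claim.

Next we vary $\lambda$. By \eqref{eq:J}--\eqref{eq:mom} and Duhamel's formula, on a
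bounded time interval the solutions at $\lambda$ and $\lambda'$ differ by
$O(|\lambda-\lambda'|)$ in every $L^p$, uniformly in the initial condition. The same
holds for $J$ and $Q$, in the norms defining $N_{k,p}$. Under a uniform bound of the
form (H3), $\psi$ is a uniform limit of solutions started at finite times, so it is
continuous in $\lambda$ as well. Thus $\mathrm H(B/2)$ is a closed condition. If
$\lambda$ is good, then by \eqref{eq:contr} and \eqref{eq:J} there are $t_1,c>0$ with
$\sum_ye^{c|y|}\sup_{\phi_0}\|J_{t_1,0}(0,y)\|_P\le1/2$ throughout a neighborhood of
$\lambda$. By the composition rule, $\sup_{\phi_0}\|J_{t,0}(0,y)\|_P$ then decays
exponentially in $t$ and $|y|$, uniformly in that neighborhood. In view of
\eqref{eq:Q}, this gives (H1)--(H4) there for all large $t$. For the remaining $t$ they
hold with constant $B$, by continuity, in a smaller neighborhood. By Proposition
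\ref{prop:boot}, the good set is therefore open in $[-1,\eps]$.

Let $\lambda_*$ be the supremum of the $\lambda$ such that all of $[-1,\lambda]$ is
good. Then $\mathrm H(B/2)$ holds at $\lambda_*$. Jensen's inequality in the
Feynman--Kac formula gives $1\ge\hat r_1\ge\exp(\lambda_*-3\E\psi_0(0)^2)$, and
$\E\psi_0(0)^2\le C\eps^2$ by Lemma \ref{lem:conc}(a). So $\lambda_*<\eps$, hence
$\lambda_*$ is not good, and $\kappa\ge1-C\eps$ there. Finally, for
$-1\le\lambda\le\lambda_*$ we have $\chi(\lambda)=\eps^2\int_0^\infty\hat r_t\,dt$ by
\eqref{eq:eqfdt} and (H3). This is finite for good $\lambda$ and infinite at $\lambda_*$. For
$\lambda<-1$, $\chi$ is finite by Griffiths' inequality. Thus $\lambda_*=\lambda_c$.
\end{proof}

\section{Relaxation of the magnetization}\label{sec:magn}

Hereafter $\lambda=\lambda_c$, the solution $\phi$ has i.i.d.\ initial data, and
$\de=\phi-\psi$. Terms $O(\cdot)$ and $o(\cdot)$ may depend on $\eps$ and $\nu$. A
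random field is \emph{homogeneous} if its joint law with $(W,\phi_0)$ is translation
invariant. For such fields we omit the site in norms and expectations.

By \eqref{eq:uu}, $u^{(t)}(y)$ converges in $L^2(\mu)$ as $t\to\infty$. Let
$u_s(y)\ge0$ be the limit, evaluated at $\psi_s$. Then $\E u_s=\E u_s^2=\kappa$, so
$\|u_s-1\|_2^2=1-\kappa$. For homogeneous $\FF_s$-measurable $\xi$ put
$\MM_s(\xi)=\E[u_s\xi]$. Since
$u_s(y)=\E[\sum_xu_t(x)\bar J_{t,s}(x,y)|\FF_s]$, we have
\begin{equation}\label{eq:cons}
\MM_t(\bar J_{t,s}\xi)=\MM_s(\xi),\qquad|\E\xi-\MM_s(\xi)|\le C\sqrt\eps\,\|\xi\|_2 .
\end{equation}
The next lemma says that the linearized dynamics remembers only this conserved
quantity, provided $\xi$ has small fluctuations on large scales. We measure these by
$$
\omega_L(\xi)=\sup_{L\le v\le2L}
\Var\big(\E[(\bar J_{s+v,s}\xi)(0)\,|\,\FF_s]\big)^{1/2}.
$$

\begin{lemma}\label{lem:forget}
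The limit $\pi_t=\kappa^{-1}\lim_{n\to\infty}\bar J_{t,-n}\one$ exists in $L^2$ and
lies in $L^{P/2}$. It is stationary and satisfies $\pi_t=\bar J_{t,s}\pi_s$,
$\E\pi_t=\MM_t(\pi_t)=1$ and $\E[\pi_t|\psi_t]=u_t/\kappa$. For every homogeneous
$\FF_s$-measurable $\xi$ and $L\ge1$,
\begin{equation}\label{eq:forget}
\|\bar J_{s+2L,s}\xi-\MM_s(\xi)\pi_{s+2L}\|_2\le C\omega_L(\xi)+CL^{-1/10}\|\xi\|_2 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\MM_s(\xi)=0$ and $\|\xi\|_2=1$. Let
$A(v)=\|\bar J_{s+v,s}\xi\|_2\le C\jb v^\eta$. For $v\in[L,2L]$, bound the mean of
$\bar J_{s+v,s}\xi$ by \eqref{eq:cons} and the fluctuation of its conditional mean by
$\omega_L(\xi)$. Bound the rest by Lemma \ref{lem:conc}(b), splitting the integral at
distance $\sqrt L$ from its upper end. This gives
$$
A(v)\le\tfrac12\sup_{v-\sqrt L\le v'\le v}A(v')+\omega_L(\xi)+CL^{-1/10}.
$$
Iterating $\lfloor\sqrt L\rfloor$ times yields \eqref{eq:forget} in this case.

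By (H2) and Lemma \ref{lem:conc}(a), $\sum_y\partial_yF^0_v(\psi_0)$ has standard
deviation at most $C\jb v^{-1/5}$. Together with Lemma \ref{lem:conc}(b) and
\eqref{eq:weakeq}, this shows that $\omega_L(\bar J_{s,s'}\one)\le CL^{-1/5}$ for all
$s'\le s$. Applying the first case to $\xi=\bar J_{s,s'}\one-\one$, we see that
$\bar J_{t,t-n}\one$ converges in $L^2$ at rate $n^{-1/10}$. The properties of $\pi$
follow from \eqref{eq:weakeq}, \eqref{eq:rev} and \eqref{eq:cons}. For general $\xi$,
apply the first case to $\xi-\kappa^{-1}\MM_s(\xi)\one$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:class}:}

\smallskip\noindent\emph{Step 1: the shape of $\de_s$.} Let $M_s=\MM_s(\de_s)$, so
$|M_s|\le Bs^{-1/2}$. Fix $L$. For $v\le2L$, Taylor's formula gives
$\|\de_{s+v}-\bar J_{s+v,s}\de_s\|_2=O(1/s)$, and hence $M_{s+v}=M_s+O(1/s)$. By Lemma
\ref{lem:conc}(b)--(d), the standard deviation of $\E[\de_{s+v}(0)|\FF_s]$ is at most
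$C\jb v^{-1/5}s^{-1/2}+O(s^{-0.7})$. Apply \eqref{eq:forget} to $\xi=\de_s$, and let
$s\to\infty$ and then $L\to\infty$. Interpolating with the $L^{P/2}$ bounds, we get
\begin{equation}\label{eq:shape}
\|\de_s-M_s\pi_s\|_{P/4}=o(s^{-1/2}),\qquad m_s=M_s+o(s^{-1/2}).
\end{equation}

\smallskip\noindent\emph{Step 2: the renormalized coupling.} Let
$\Gamma(\rho)=-\frac16\MM_\rho(\bar S_{\rho,0}(\pi_0,\pi_0,\pi_0))$. By the chain rule,
\eqref{eq:cons} and Proposition \ref{prop:parity},
$$
|\Gamma(\rho+\rho')-\Gamma(\rho)-\Gamma(\rho')|\le C\jb\rho^{0.3}\jb{\rho'}^{0.3}.
$$
Repeated halving gives $|\Gamma(n\rho)-n\Gamma(\rho)|\le Cn\jb\rho^{0.6}$ for integer
$n$. Since also $|\Gamma(\rho)|\le C\rho$, the limit
$\gamma=\lim_{\rho\to\infty}\Gamma(\rho)/\rho$ exists. By \eqref{eq:S} and Jensen's
inequality, $\gamma\ge\E[u_0\pi_0^3]-C\eps\ge1-C\eps>0$.

\smallskip\noindent\emph{Step 3: the dichotomy.} By \eqref{eq:T0}, \eqref{eq:S} and
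\eqref{eq:shape}, uniformly in $0\le\rho\le s^{4/5}$,
$$
M_{s+\rho}=M_s-\gamma\rho M_s^3+o(s^{4/5-3/2}).
$$
Along the blocks of $[1,\infty)$, the bounded sequence $y_i=\sqrt{s_i}M_{s_i}$ thus satisfies
$$
y_{i+1}-y_i=s_i^{-1/5}\big(y_i/2-\gamma y_i^3+o(1)\big).
$$
The steps tend to zero, and eventually a point where $y/2-\gamma y^3\ne0$ can be
crossed in only one direction. So $y_i$ converges. As $\sum s_i^{-1/5}=\infty$, the
limit is a zero of $y/2-\gamma y^3$. With \eqref{eq:shape}, this proves the first
assertion. If $\nu$ is symmetric then $m_t=0$.

\smallskip\noindent\emph{Step 4: a rate for unmagnetized laws.} If $\nu$ is
unmagnetized, then $Z(t)=\sup_{s\ge t}\sqrt s\,\|\de_s\|_{P/4}$ tends to zero by
\eqref{eq:shape}. Since $M_\infty=0$, summing \eqref{eq:T0} over the blocks of
$[t,\infty)$ gives $\sqrt t\,|M_t|\le C(Z(t)^3+t^{-1/20})$. Bound $m_t-M_t$ by
\eqref{eq:cons}, and $\de_t-m_t$ by Lemma \ref{lem:conc}(b)--(d). The result is
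$$
Z(t)\le C\sqrt\eps\,Z(t/2)+CZ(t)^3+O(t^{-1/20}).
$$
Hence $Z(t)=O(t^{-1/20})$, that is,
\begin{equation}\label{eq:rate}
\|\de_t\|_{P/4}=O(t^{-0.55}).
\end{equation}
By \eqref{eq:T1} and \eqref{eq:S}, on every block we then have
\begin{equation}\label{eq:block0}
\|(J_{s_{i+1},s_i}-\bar J_{s_{i+1},s_i})(x,y)\|_8=O(s_i^{-1/4})\,h_{\rho_i}(x-y).
\end{equation}
Write $J_{t,s}-\bar J_{t,s}=\sum_i\bar J_{t,s_{i+1}}
(J_{s_{i+1},s_i}-\bar J_{s_{i+1},s_i})J_{s_i,s}$. By (H1), \eqref{eq:weakeq} and
\eqref{eq:blocks}, uniformly in $t\ge s\ge1$,
\begin{equation}\label{eq:JJbar}
\|(J_{t,s}-\bar J_{t,s})(x,y)\|_2=O(s^{-1/25})\,h_{t-s}(x-y).
\end{equation}

\smallskip\noindent\emph{Step 5: shifts.} Let $\nu$ be unmagnetized and put
$m_t(c)=\E F^0_t(\phi_0+c\one)$. This is non-decreasing in $c$, and
$|m_t''|\le C\jb t^{0.52}$ by (H2). By translation invariance, for $0<s\le t$,
$$
m_t'(0)=\E[U\xi],\qquad U=u^{(t-s)}(0)(\phi_s)\ge0,\quad\xi=(J_{s,0}\one)(0)>0 .
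$$
By \eqref{eq:JJbar} we can fix $s$ so that $\E U\ge1/2$ and $\|U\|_2\le2$ for all
$t\ge s$. Choose $a>0$ with $\mathbb P(\xi<a)\le1/64$. Then
$m_t'(0)\ge a\,\E[U1_{\xi\ge a}]\ge a/4$. So for a small $a'>0$, any $c>0$ and all large $t$,
$$
m_t(c)\ge m_t(a't^{-0.52})\ge m_t(0)+\tfrac18aa't^{-0.52}.
$$
If the shifted law were also unmagnetized, then by \eqref{eq:rate} both $m_t(c)$ and
$m_t(0)$ would be $O(t^{-0.55})$, a contradiction. The case $c<0$ is the same. \qed

\section{Response and covariance in the aging regime}\label{sec:resp}

In this section constants may also depend on $\nu$, on the test functions and on the
perturbation. For $g\in\GG$ and $0\le s\le t$ define the homogeneous field
$$
w_s(y)=w^{g,t}_s(y)=\sum_x(\partial_y\bP_{t-s}g_x)(\phi_s),
$$
and let $\alpha(g)=\kappa^{-1}\sum_y\E[\partial_yg(\psi_0)u_0(y)]$. Note that
$\alpha(\phi(0))=1$.

\begin{proposition}\label{prop:back}
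The norm $\|w_s\|_2$ is bounded uniformly in $\sqrt t\le s\le t$. As $t-s\to\infty$
with $s\ge\sqrt t$,
$$
\|w_s-\alpha(g)(s/t)^\theta u_s\|_2\to0 .
$$
\end{proposition}

\begin{proof}
Let $V=V(t)=1+\sup_{\sqrt t\le s\le t}\|w_s\|_2$ and $a(s)=\E[w_s\pi_s]$. The terminal
value $w_t$ is a bounded local function of $\phi_t$. So $|w_s|\le C\jb{t-s}^\eta$, and
$a(t)\to\alpha(g)$ by (H3) and Lemma \ref{lem:forget}. For homogeneous
$\FF_s$-measurable $\xi$,
\begin{equation}\label{eq:dual}
\E[w_s\xi]=\E[w_{s'}\,J_{s',s}\xi],\qquad s\le s'\le t .
\end{equation}
Regard $w_s$ as a function of $\phi_s$. As in \eqref{eq:D2F}, for $s\ge\sqrt t$,
\begin{equation}\label{eq:dw}
\|\partial_cw_s(y)\|_2\le V\sum_{\rho\in\DD(t-s)}\ell_\rho(y-c)
+C\jb{t-s}^{2\eta}h_{t-s}(y-c),
\end{equation}
where the last term comes from the second derivatives of $g$. For all $s\le t$, the same
bound holds in the supremum norm with $C\jb t^\eta$ in place of $V$.

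\smallskip\noindent\emph{Step 1: the shape of $w_s$.} Fix $L$ and let $v\in[L,2L]$. The
variable in the definition of $\omega_L(w_s)$ is
$Z=\sum_y\partial_yF^0_v(\psi_s)w_s(y)$. In $L^2$, its derivative in $\psi_s(c)$ is at
most $CVv^{0.52}h_v(c)$. Its derivative in $\phi_s(c)$ is at most $Cv^\eta$ times the
convolution of $h_v$ with the right side of \eqref{eq:dw}. So Lemma \ref{lem:conc}(a) gives
$$
\|Z-\E[Z|\FF_{-\infty}]\|_2\le CVv^{-0.23+}+
CVv^\eta\sum_\rho\jb\rho^{0.52+}\jb{v\vee\rho}^{-0.75+}\le CVL^{-1/5}.
$$
By Lemma \ref{lem:conc}(d), (H1) and the uniform version of \eqref{eq:dw}, the standard
deviation of $\E[Z|\FF_{-\infty}]$ is at most
$Ct^{3\eta}\sum_\rho\jb\rho^{0.52+}\jb{s\vee\rho}^{-5/4}=o(1)$. Thus
$\omega_L(w_s)\le CVL^{-1/5}+o(1)$. The same argument, applied to $u^{(\tau)}(\psi_s)$ with
$\tau\to\infty$, gives $\omega_L(u_s)\le CL^{-1/5}$.

Take $s'=s+2L$ in \eqref{eq:dual}, with $\xi$ one of $w_s$, $u_s$, $\pi_s$. Replacing
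$J$ by $\bar J$ there makes an error $O(t^{2\eta}s^{-1/2})=o(1)$, by (H2) and (H3). (Note
that $u_s\in L^P$ by (H4).) For $\xi=\pi_s$ this gives $a(s+2L)=a(s)+o(1)$. For the other
two choices apply \eqref{eq:forget}. Since $L$ is arbitrary, we obtain
$$
\E[w_su_s]=\kappa a(s)+o(V),\qquad\E w_s^2=a(s)\E[w_su_s]+o(V^2).
$$
As $\E u_s^2=\kappa$, it follows that
\begin{equation}\label{eq:wshape}
\|w_s-a(s)u_s\|_2=o(V).
\end{equation}

\smallskip\noindent\emph{Step 2: the amplitude.} Over the blocks of $[s,t]$, by \eqref{eq:dual},
$$
a(s_i)-a(s_{i+1})=\E\big[w_{s_{i+1}}(J_{s_{i+1},s_i}-\bar J_{s_{i+1},s_i})\pi_{s_i}\big].
$$
If $\nu$ is unmagnetized, then by \eqref{eq:block0} and \eqref{eq:blocks} these
increments sum to $o(V)$. If $\nu$ is magnetized, then $3\gamma s_iM_{s_i}^2\to\theta=3/2$.
By \eqref{eq:T1} and \eqref{eq:S}, the last two increments are $O(Vt^{-1/5})$. For the
others, \eqref{eq:T1}, \eqref{eq:shape} and \eqref{eq:wshape} give
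\begin{align*}
a(s_i)&=\big(1-3\Gamma(\rho_i)M_{s_i}^2\big)a(s_{i+1})+o(Vs_i^{-1/5})\\
&=(s_i/s_{i+1})^\theta a(s_{i+1})+o(Vs_i^{-1/5}).
\end{align*}
The errors add up to $o(V)\sum_i(s/s_i)^\theta s_i^{-1/5}=o(V)$. So in both cases
$a(s)=\alpha(g)(s/t)^\theta+o(V)$.

Consequently $\|w_s\|_2\le C+o(V)$ whenever $t-s\to\infty$, while $w_s$ is bounded when
$t-s$ is. Hence $V$ is bounded, and the proposition follows from \eqref{eq:wshape}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:fdt}:} By definition,
$$
R_{f,g}(s,t)=\sum_y\E[\mathsf b_y(\phi_s)w_s(y)]
+\sum_{y,z}\E[\mathsf a_{yz}(\phi_s)\,\partial_zw_s(y)],
$$
which is $O(t^\eta)$ for all $s\le t$. Let $\sqrt t\le s\le t-\sqrt t$, and put
$a=\alpha(g)(s/t)^\theta$ and $\bar w_v=u^{(t-v)}(\psi_v)$. By Proposition \ref{prop:back},
$w_{s+L}-a\bar w_{s+L}\to0$ in $L^2$ for every fixed $L\ge0$. We check that also
$\partial_zw_s(y)-a\,\partial_z\bar w_s(y)\to0$ in $L^2$. For $L\ge1$,
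\begin{align*}
\partial_zw_s(y)={}&\sum_b\E\big[w_{s+L}(b)\,Q_{s+L,s}(b;y,z)\,\big|\,\FF_s\big]\\
&+\sum_{b,c}\E\big[\partial_cw_{s+L}(b)\,J_{s+L,s}(b,y)J_{s+L,s}(c,z)\,\big|\,\FF_s\big],
\end{align*}
and likewise for $\bar w$. By \eqref{eq:dw}, the second sum has $L^2$ norm at most
$CL^{2\eta}\sum_\rho\jb\rho^{0.52+}\jb{L\vee\rho}^{-5/2}\le C/L$. In the first sum,
$Q_{s+L,s}-\bar Q_{s+L,s}\to0$ by (H3) and Lemma \ref{lem:higher}. Letting $t\to\infty$ and
then $L\to\infty$ proves the assertion.

By (H3) and the moment bounds, the coefficients of $\bA_f$ may be evaluated at $\psi_s$
instead of $\phi_s$, with an error $o(1)$. Using \eqref{eq:adm}, we get
$$
R_{f,g}(s,t)=a\sum_x\mu(\bA_fF^x_{t-s})+o(1)
=a\eps^2\sum_y\mu\big(\partial_yf\,u^{(t-s)}(y)\big)+o(1).
$$
The last sum tends to $\kappa\alpha(f)$, which proves \eqref{eq:R}.

By Lemma \ref{lem:conc}(d) and (H1), the initial data contribute $O(t^{2\eta})$ to
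$\KK_{f,g}(s,t)$. So by the Clark--Ocone formula and translation invariance,
$$
\KK_{f,g}(s,t)=2\eps^2\int_0^s\E[w^{f,s}_vw^{g,t}_v]\,dv+O(t^{2\eta}).
$$
The integrand is always $O(t^{2\eta})$. For $\sqrt t\le v\le s-\sqrt t$ it equals
$\kappa\alpha(f)\alpha(g)(v^2/st)^\theta+o(1)$, by Proposition \ref{prop:back}. Integration
gives \eqref{eq:K}. Finally, by \eqref{eq:R} and the bound $R_{f,g}=O(t^\eta)$,
$$
\int_0^sR_{f,g}(v,t)\,dv=\eps^2\kappa\,\alpha(f)\alpha(g)\frac{s}{\theta+1}(s/t)^\theta+o(t).
$$
Comparing with \eqref{eq:K} yields \eqref{eq:fdt}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:spin}:} By \eqref{eq:eqfdt},
$-K'(t)=\eps^2r_t(0)\le C_0\jb t^{-d/2}$. By \eqref{eq:rev},
$r_{2t}(0)\ge\sum_zr_t(z)^2$. This is at least a constant times $\jb t^{-d/2}$, because
$\hat r_t\ge\kappa$ and $r_t\le C_0h_t$. Since $R(s,t)=\eps^2\E J_{t,s}(0,0)$, the asymptotics
of $R$ follow from \eqref{eq:JJbar}. By the Clark--Ocone formula and Lemma \ref{lem:conc}(d),
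$$
\KK(s,t)=2\eps^2\int_0^s\sum_c\E\big[\partial_cF^0_{s-v}(\phi_v)\,
\partial_cF^0_{t-v}(\phi_v)\big]dv+O(t^{2\eta-d/2}).
$$
By \eqref{eq:JJbar} and (H1), replacing $\phi_v$ by $\psi_v$ changes the integrand by
$O(\jb v^{-1/25}t^{2\eta-d/2})$. By \eqref{eq:rev} the new integrand is $r_{t+s-2v}(0)$. Hence
$$
\KK(s,t)=\eps^2\int_{t-s}^{t+s}r_v(0)\,dv+o(t^{1-d/2}),
$$
which is the stated form of $\KK$. In the same way,
$$
\int_0^sR(v,t)\,dv=\eps^2\int_{t-s}^tr_v(0)\,dv+o(t^{1-d/2}).
$$
Since $r_v(0)$ is convex, non-increasing and of exact order $v^{-d/2}$, we have
$|\partial_vr_v(0)|\le Cr_v(0)/v$ for $v\ge1$. So for $t=\tau s$ the ratio of the two integrals
of $r_v(0)$ is $1/2+O(1/\tau)$. \qed

\end{document}
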